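\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb}

\newcommand{\g}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\Si}{\Sigma}
\newcommand{\p}{\partial}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\bI}{\mathbb I}
\newcommand{\bR}{\mathbb R}
\newcommand{\sB}{\mathsf B}
\newcommand{\sK}{\mathsf K}
\newcommand{\sL}{\mathsf L}
\newcommand{\Cd}{\dot C^\infty}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{lemma}{Lemma}[section]
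\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Geometric boundary data for the Einstein equations]{Geometric boundary
data for the vacuum Einstein equations without a convexity assumption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the initial boundary value problem (IBVP) for the vacuum Einstein
equations is locally well-posed when one prescribes the conformal class of the
timelike boundary and the function $H+\ell R$. Here $H$ and $R$ are the mean
curvature and scalar curvature of the boundary and $\ell>0$ is a constant. The
only hypothesis is an explicit inequality at the corner, which every solution
satisfies for small $\ell$ and which cannot be dropped for fixed $\ell$. Taking
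$\ell$ to be an explicit function of the data at the corner removes this
hypothesis. We obtain a gauge-independent parametrization of all germs of vacuum
spacetimes with timelike boundary, in every dimension and for every cosmological
constant.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a compact connected $n$-manifold, $n\ge2$, with boundary
$\Si\neq\emptyset$. Put $M=[0,1)\times S$ and $\cC=[0,1)\times\Si$, write $t$ for
the first coordinate, and identify $S$ with $\{t=0\}$. We consider
\emph{ST-metrics}, i.e.\ Lorentz metrics $g$ defined near $S$ for which $S$ is
spacelike and $\cC$ is timelike, and study the IBVP for
\begin{equation}\label{vac}
\Ric_g=\Lambda g,\qquad \Lambda\in\bR .
\end{equation}
All data and solutions are $C^\infty$. We denote by $\g$ the metric induced on
$\cC$, by $R_\g$ its scalar curvature, by $\nu$ the outward unit normal, by
$A=\frac12\cL_\nu g|_{T\cC}$ the second fundamental form, and we set
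$H=\tr_\g A$ and $\Pi=H\g-A$. The level sets of $t$ are $S_t$ and $\Si_t$, and
$M_\tau$, $\cC_\tau$ are the parts of $M$, $\cC$ where $t\le\tau$.

\subsection{Well-posed IBVP}
When there is no boundary, germs of solutions along $S$ are classified by their
Cauchy data \cite{CB}. For a boundary at finite distance, well-posed formulations
were found by Friedrich--Nagy \cite{FN} and Kreiss--Reula--Sarbach--Winicour
\cite{KRSW}. Their boundary data depend on a gauge, which leads to Friedrich's
problem of geometric uniqueness \cite{Fr}. An and Anderson \cite{AA} proved
existence and geometric uniqueness for $n=3$ by expressing the boundary
conditions through a wave map attached to $g$. Their data depend on an auxiliary
vector field, on the initial surface and, through the wave map, on the metric in
the interior. They ask in \cite[\S1.2]{AA} whether the solutions can instead be
parametrized by \emph{geometric} boundary data, formed from $\g$ and $A$ alone.
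The question is restated as open in \cite{AA3}.

Several partial answers are known. Fournodavlos--Smulevici treat totally geodesic
and umbilic boundaries \cite{FS1,FS2}, where no free function is prescribed. An
and Anderson \cite{AA1} prove well-posedness for the Dirichlet data $\g$ under a
convexity assumption: $\Pi$ or $-\Pi$ must be a Lorentz metric of the same type
as $\g$. This is the result closest to ours. Their twisted Dirichlet data
\cite{AA2} need no convexity, but are not formed from $(\g,A)$ alone. For the data
$([\g],H)$ of \cite{An}, injectivity and dense range results for the linearized
problem are given in \cite{AA3}. However, Liu--Reall--Santos--Wiseman \cite{LRSW}
show that this linearized problem is ill-posed already at the round cylinder in
Minkowski space.

We add an intrinsic term to the mean curvature. For a constant $\ell>0$, a
Lorentzian conformal class $[\s]$ on $\cC$ and a function $\psi$ on $\cC$, the
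boundary conditions are
\begin{equation}\label{bc}
[\g]=[\s],\qquad H+\ell R_\g=\psi\qquad\text{on }\cC .
\end{equation}
The initial data $\bI=(g_S,\kappa,\theta)$ are the metric and second fundamental
form of $S$, together with the corner angle $\theta\in C^\infty(\Si)$, which is the
initial velocity of the boundary. It is defined by
$N=\cosh\theta\,\nu_S+\sinh\theta\,\mathsf n$, where $\nu_S$ is the future unit
normal of $S$, $\mathsf n$ is the outward unit normal of $\Si$ in $S$, and $N$ is
the future unit normal of $\Si$ in $\cC$. The motion of the boundary turns out to
be governed by the tensor
\[
Z=\ell^{-1}\g+2\Pi .
\]

\begin{Definition}\label{data}
A \emph{formal solution} for $(\bI,[\s],\psi)$ is an ST-metric which induces
$\bI$ and satisfies \eqref{vac} and \eqref{bc} to infinite order at $t=0$. The
data are \emph{$\ell$-compatible} if a formal solution exists. They are
\emph{$\ell$-admissible} if in addition
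\begin{equation}\label{adm}
Z(N,N)<0,\qquad Z|_{T\Si}>0\qquad\text{on }\Si .
\end{equation}
\end{Definition}

Compatibility consists of the constraint equations on $S$ and the usual corner
conditions. It is necessary for existence, and involves $([\s],\psi)$ only
through its Taylor series at $\Si$. Condition \eqref{adm} is an explicit
inequality on the data, cf.\ \eqref{cornerR}--\eqref{cornerZ}.

We call a metric \emph{$\ell$-admissible on $M_\tau$} if $dt$ and $\p_t$ are
timelike and, on $\cC_\tau$, $Z(dt,dt)<0$ and $Z$ is positive definite on the
covectors annihilating $\p_t$. Every metric on $M_\tau$ with $dt$ and $\p_t$
timelike has this property for all small $\ell$. If \eqref{adm} holds, choose the
product structure of $M$ so that $\p_t$ is timelike and equals $N$ on $\Si$. The
metric is then $\ell$-admissible on $M_\tau$ for small $\tau$.

\begin{Theorem}[Well-posed IBVP]\label{exist}
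Let $\ell>0$.
\begin{enumerate}
\item For all $\ell$-admissible data $(\bI,[\s],\psi)$ there is an ST-metric $g$
near $S$ which induces $\bI$ and solves \eqref{vac}, \eqref{bc}.
\item Let $g$ be a solution which is $\ell$-admissible on $M_\tau$. Suppose that
$\ell_i\to\ell$, and that a sequence of $\ell_i$-compatible data converges to the
data of $g$, in $C^\infty$ on $S$ and $\cC_\tau$. Then for large $i$ these data
have solutions $g_i$ on all of $M_\tau$, with $g_i\to g$ in $C^\infty$.
\end{enumerate}
\end{Theorem}

\subsection{Geometric uniqueness}
The conditions \eqref{bc} are local and involve no gauge, foliation or initial
surface. Uniqueness therefore takes the same form as for the Cauchy problem.

\begin{Theorem}[Geometric uniqueness]\label{unique}
Let $g_1,g_2$ be solutions with the same $\ell$-admissible data. Then
$\phi^*g_2=g_1$ for a diffeomorphism $\phi$ between neighborhoods of $S$ which is
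the identity on $S\cup\cC$.
\end{Theorem}

Next we remove the hypothesis \eqref{adm}. Let $\mu(\bI)\ge1$ be the bound for the
geometry of the corner defined in \eqref{mu}, and set
\begin{equation}\label{ell}
\ell(\bI,\psi)=\frac1{10\,(\mu(\bI)+\max_\Si|\psi|)} .
\end{equation}
Let $\mathcal I\times_c\mathcal B$ be the set of all $(\bI,[\s],\psi)$ which are
$\ell(\bI,\psi)$-compatible, with $([\s],\psi)$ taken as a germ along $\Si$. Let
$\mathcal M$ be the set of germs along $S$ of \emph{all} ST-metrics solving
\eqref{vac}, modulo diffeomorphisms equal to the identity on $S\cup\cC$.

\begin{Theorem}\label{moduli}
For every ST-solution $g$ of \eqref{vac}, with initial data $\bI$, there is
exactly one $\ell_g>0$ such that $\ell_g=\ell(\bI,H+\ell_gR_\g)$. The map
\[
D:\mathcal M\to\mathcal I\times_c\mathcal B,\qquad
D(g)=(\bI,\,[\g],\,H+\ell_gR_\g),
\]
is a bijection. It commutes with all diffeomorphisms preserving $S$ and $\cC$, and
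its inverse is continuous in the sense of Theorem \ref{exist}(2).
\end{Theorem}

Thus one can decide whether two solutions are isometric near $S$ from their
initial data and the pairs $(\g,A)$ alone. The corresponding bijection in
\cite{AA} depends on a choice of gauge sources, carries an infinite jet of corner
data, and allows only a subgroup of the diffeomorphisms of $S$. Here the only
corner datum is $\theta$. It cannot be omitted: all round tubes in Minkowski space
are conformal near $\Si$, and for them \eqref{bc} is a second order ODE for the
radius. For $\ell=0$ this was observed in \cite{LSW}, cf.\ also \cite{AA3}.

The adjustment of $\ell$ in Theorem \ref{moduli} is necessary.

\begin{Proposition}\label{sharp}
Let $\Lambda=0$. For every $\ell>0$ and $n\ge2$ there are $\ell$-compatible data,
with $Z=0$ on one component of $\Si$, for which the conclusion of Theorem
\ref{unique} fails.
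\end{Proposition}

\subsection{Further remarks}
The number $\ell_g$ is defined through maxima over $\Si$. We do not know whether a
single local operator in $(\g,A)$, with no such constant, gives a well-posed
problem at every solution. The results are local in time, and we do not construct
a maximal development. Our estimates lose derivatives, as one expects for any data
containing $[\g]$, cf.\ \cite{SAL}.

From \cite{AA1} we take the idea of splitting off the normal displacement $f$ of
the boundary, reading the Gauss equation as a wave equation for $f$, and using a
Nash--Moser iteration. The use of Dirichlet and Sommerfeld conditions in harmonic
gauge follows \cite{KRSW,AA}. Up to constants, $H+\ell R_\g$ is the trace of the
junction condition in the braneworld model of \cite{DGP}, where the curvature term
is known to give the bending mode a kinetic term \cite{LPR}. The main new step is
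the choice of boundary gauge in \S2. In this gauge the components of the metric
with Neumann conditions couple to $f$ through a symmetric operator, so that the
terms which would lose a derivative cancel in the energy identity. This
cancellation uses the sign of $Z$.

The paper is organized as follows. In \S2 we set up an expanded linear system, and
in \S3 we solve it with tame estimates. Theorem \ref{exist} is proved in \S4, and
the remaining results in \S5. The Appendix, \S6, contains the existence proof for
the model problem, the linearization formulas and the analysis at the corner.

\section{The expanded system of metric variations and boundary displacements}

Fix a metric $\bar g$ which is $\ell$-admissible on $M_{\tau_0}$, extended as a
smooth tensor to $t\ge-1$. For $0<\tau\le\tau_0$, let $|\cdot|_m$ be the $C^m$ norm
over $-1\le t\le\tau$, and let $\Cd$ denote the smooth sections which vanish for
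$t\le0$. We linearize at smooth metrics $g$, not necessarily Einstein, with
\begin{equation}\label{nbhd}
|g-\bar g|_d\le\delta .
\end{equation}
The integer $d$ will be increased, and $\delta>0$ decreased, finitely many times.
Constants are independent of $g$ and $\tau$, and locally uniform in $\ell$. This
holds for the Sobolev and interpolation inequalities because they are applied on
$[-1,\tau]$. A prime denotes linearization at $g$, and vectors are identified with
$1$-forms.

\subsection{The expanded system for $(k,f,w)$}
Put
\[
\cE=\Ric_g-\Lambda g,\qquad \Psi=H+\ell R_\g,\qquad
\widehat\Psi=H+\ell\big(H^2-|A|^2+(n-1)\Lambda\big).
\]
The Gauss equation on $\cC$ is the identity
\begin{equation}\label{gauss}
\ell^{-1}(\Psi-\widehat\Psi)=\cG(\cE),\qquad \cG(k):=\tr_gk-2k(\nu,\nu).
\end{equation}
With $\beta k=\dv k-\frac12d\tr k$ and $\delta^*V=\frac12\cL_Vg$, we have the
standard identities
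\begin{equation}\label{bianchi}
\beta\cE=0,\qquad 2\beta\delta^*V=\Box V+\Ric(V),\qquad \cE'(\cL_Xg)=\cL_X\cE .
\end{equation}
The operator $Lk=\cE'k-\delta^*\beta k$ equals $-\frac12\Box k$ up to terms of
order zero.

Choose a collar $\{-1<x\le0\}$ of $\Si$ in $S$, and a cutoff $\chi(x)$ supported
in it with $\chi=1$ near $x=0$. Extend $\nu$ as the unit normal of the level sets
of $x$, write $\top$ for restriction to these level sets, and let
$T=\p_t/|\p_t|$. For a tangential $1$-form, $\perp$ denotes the part orthogonal to
$T$. Given a symmetric $2$-tensor $k$, define
\[
a=k(\nu,\cdot)^\top,\qquad b=a^\perp,\qquad a_0=a(T),\qquad
p=\tfrac12\big(k(\nu,\nu)-\tr k^\top\big).
\]
Let $\e\in(0,1)$ be a small constant, to be fixed in Lemma \ref{energy}, and put
\[
r=\e(p-a_0),\qquad v=\e r-p,\qquad y=(k^\top,v),\qquad z=(b,r).
\]
The components $(y,z)$ determine $k$, since
\begin{equation}\label{inv}
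p=\e r-v,\qquad a_0=-c_1r-v,\qquad a=b+(c_1r+v)T,\qquad c_1:=\e^{-1}-\e .
\end{equation}

The unknown is $U=(k,f,w)$, where $f$ and $w$ are functions on $\cC$. We associate
to it
\begin{equation}\label{hdef}
h=k+\cL_Xg,\qquad u=\frac{w-\ell^{-1}f}{n-1},\qquad V=\beta k ,
\end{equation}
where $X$ is any vector field equal to $f\nu$ on $\cC$. The tensor $h$ is the
variation of the metric and $u$ is the variation of the conformal factor. The
quantities $h^\top=k^\top+2fA$, $\Psi'h$ and $\widehat\Psi'h$ on $\cC$ do not depend
on the extension $X$. With $c_2=\ell^{-1}(1-\e^2)^{-1}$, the \emph{expanded
system} is
\begin{subequations}\label{sys}
\begin{align}
Lk&=J_0&&\text{in }M_\tau,\label{s0}\\
k^\top+2fA-u\g=J_1,\qquad v-w&=J_2&&\text{on }\cC_\tau,\label{s1}\\
(V^\top)^\perp=J_3,\qquad V(\nu)-V(T)&=J_4&&\text{on }\cC_\tau,\label{s2}\\
\ell^{-1}\widehat\Psi'h=J_5,\qquad \ell^{-1}\Psi'h+c_2V(\nu)&=J_6
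&&\text{on }\cC_\tau.\label{s3}
\end{align}
\end{subequations}
The second equation in \eqref{s1} is a gauge condition, which fixes the splitting
of $h$ in \eqref{hdef}. Only $n$ of the $n+1$ components of $V$ are prescribed on
$\cC$. The last one will be recovered from \eqref{s3} and \eqref{gauss}.

\subsection{Reduction to a symmetric form}
We first describe a model problem. Let $\mathbb E$ be a Euclidean vector bundle
with metric connection $D$, both pulled back from $S$. Suppose that over the
collar it has a parallel orthogonal splitting
$\mathbb Y\oplus\mathbb B\oplus\bR$. Write its sections there as $k=(y,b,r)$, and
put $z=(b,r)$. For $U=(k,f,w)$ define $\sL U=(F,G_y,G_b,G_r,G_f,G_w)$ by
\begin{equation}\label{model}
\begin{aligned}
-\Box_gk&=F&&\text{in }M_\tau,\\
y&=G_y&&\text{on }\cC_\tau,\\
D_\nu z+(0,\alpha\,\p_tr)-\e B_0z-B_1f&=(G_b,G_r)&&\text{on }\cC_\tau,\\
-\dv_\g(Z\,df)-B_2z&=G_f&&\text{on }\cC_\tau,\\
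-\Box_\g w&=G_w&&\text{on }\cC_\tau.
\end{aligned}
\end{equation}
Here $\Box_g$ is formed with $D$, $\alpha$ is a positive function, and
\[
\sB=\begin{pmatrix}\e B_0&B_1\\ B_2&0\end{pmatrix}
\]
is a first order differential operator on $\cC$, acting on $\xi=(z,f)$, whose
principal coefficients are \emph{skew-symmetric} matrices.

We call an operator $\sK$ with the same target as $\sL$ \emph{subordinate} if each
of its components is a linear combination, with smooth coefficients, of the
following quantities:
\begin{equation}\label{sub}
\begin{aligned}
F&:\ k,\ Dk; & G_r&:\ k,\ f,\ w,\ df,\ dw;\\
G_y&:\ f,\ w; & G_f,\,G_w&:\ k,\ f,\ w,\ df,\ dw,\ D_\nu y,\ \p_tr.\\
G_b&:\ k,\ f,\ w;\qquad
\end{aligned}
\end{equation}
A system is \emph{of model type} if it has the form $(\sL+\sK)U=\cF$ with $\sK$
subordinate, and all its coefficients are smooth functions of the point and of a
fixed finite jet of $g$.

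\begin{lemma}\label{reduce}
The system \eqref{sys} is equivalent to a system of model type, in which $B_0$ is
independent of $\e$ and $\cF$ is obtained from $J=(J_0,\dots,J_6)$ by a
differential operator of order two.
\end{lemma}

\begin{proof}
Over the collar, the components $(y,b,r)$ identify $S^2T^*M$ with a fixed bundle
$\mathbb Y\oplus\mathbb B\oplus\bR$. Here $\mathbb B=T^*\Si$ has a fixed metric, and
we identify $T^\perp$ with it isometrically, using the positive square root. For
$g=\bar g$, transport along the $t$-lines extends this to an isomorphism of
$S^2T^*M$ with a bundle $\mathbb E$ pulled back from $S$. For nearby $g$ we
interpolate between the two identifications with $\chi$. Then $2L=-\Box_g$ up to
first order terms.

Suppose first that $J_1,\dots,J_6$ vanish. By \eqref{s1}, $y$ is a linear
combination of $f$ and $w$. Write $\equiv$ for equality on $\cC$ modulo
undifferentiated terms in $k,f,w$. Equations \eqref{s1} give $p+w=\e r$ and
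\[
\dv_\g k^\top-d\tr k^\top\equiv-(n-1)\,du+2\Pi\,df=-dw+Z\,df .
\]
Hence \eqref{linV} and \eqref{inv} give
\begin{equation}\label{V}
V^\top\equiv\nabla_\nu a-\e\,dr+Z\,df,\qquad
V(\nu)\equiv\e\,\nu(r)-\nu(v)+\dv_\g a ,
\end{equation}
and in particular
\begin{equation}\label{VT}
V(T)\equiv-c_1\nu(r)-\nu(v)-\e\,T(r)+Z(T,df).
\end{equation}
Also $\dv_\g a\equiv\dv_\g b+c_1T(r)+T(w)$. Since $c_1+\e=\e^{-1}$, the equations
\eqref{s2}, the second multiplied by $\e$, become
\begin{align*}
D_\nu b-\e(dr)^\perp+(Z\,df)^\perp&\equiv0,\\
\nu(r)+T(r)+\e\dv_\g b+c_1Z(T,df)&\equiv\e^{-1}Z(T,df)-\e\,T(w).
\end{align*}
In the last line we added $c_1Z(T,df)$ to both sides. By \eqref{linPsi} and
\eqref{inv}, the first equation of \eqref{s3} becomes
\[
-\la Z,\nabla^2f\ra-\dv_\g(Zb)-c_1Z(T,dr)\equiv
Z(T,dw)-\tfrac12\la Z,\nabla_\nu k^\top\ra .
\]
Up to subordinate terms these are the third and fourth lines of \eqref{model}, with
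$\alpha=|\p_t|^{-1}$ and
\begin{gather*}
B_0z=\big((dr)^\perp,\,-\dv_\g b\big),\qquad
B_1f=-\big((Z\,df)^\perp,\,c_1Z(T,df)\big),\\
B_2z=\dv_\g(Zb)+c_1Z(T,dr).
\end{gather*}
To leading order $B_0^*=B_0$ and $B_1^*=B_2$, which is the required skew-symmetry.

Finally, since $h^\top=u\g$, \eqref{linPsi2} gives
\[
\ell^{-1}\Psi'h\equiv-\Box_\g w+\ell^{-1}
\big(\tfrac12\tr\nabla_\nu k^\top-\dv_\g a\big).
\]
Eliminate $\nu(r)$ between \eqref{V} and \eqref{VT}, and use $V(T)=V(\nu)$ and
$1+\e/c_1=\ell c_2$. The result is
\[
\dv_\g a\equiv\ell c_2\big(V(\nu)+\nu(v)\big)
+\frac\e{c_1}\big(\e\,T(r)-Z(T,df)\big).
\]
Thus $V(\nu)$ cancels from the second equation of \eqref{s3}, which now expresses
$\Box_\g w$ through $D_\nu y$, $\p_tr$, $df$ and undifferentiated terms.

At each step we multiplied an equation by a nonzero constant, or added to it a
tangential operator of order at most two applied to earlier equations. These steps
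are reversible, and apply equally for general $J$.
\end{proof}

\begin{remark}\label{somm}
We allow the summands $\mathbb B$ and $\bR$, and the unknowns $f,w$, to be absent.
A wave system $\Box_gV+(\text{lower order})=F$ with Dirichlet conditions is then of
model type. It remains so if the condition on one component $r$ is replaced by a
Sommerfeld condition $\nu(r)+\alpha\,\p_tr+O(V)=G_r$ with $\alpha>0$.
\end{remark}

\section{Analysis of the linearized system}

Integrals over $S_t$ and $\Si_t$ are taken with the measures $dv_g/dt$ and
$dv_\g/dt$. Moving a term of order zero into $\sK$, we may assume that
\[
\sB=\sB^0\p_t+\sB_t ,
\]
where $\sB^0$ is a skew-symmetric matrix and $\sB_t$ is a symmetric first order
operator on $\Si_t$ of the same block form. Using positive definite norms of all
first derivatives, including $\p_t$, define
\begin{align*}
E(t)&=\int_{S_t}|k|^2+|Dk|^2+\int_{\Si_t}f^2+|df|^2+w^2+|dw|^2,\\
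\|U\|_t^2&=\sup_{s\le t}E(s)+\int_{\cC_t}|D_\nu y|^2+(\p_tr)^2,\\
[\cF]_t&=\|F\|_{L^2(M_t)}+\|G_y\|_{H^1(\cC_t)}+\inf\|\widetilde G\|_{H^1(M_t)}
+\|G_r\|_{L^2(\cC_t)}+\int_0^t\|(G_f,G_w)\|_{L^2(\Si_s)}ds .
\end{align*}
The infimum is over extensions $\widetilde G\in\Cd$ of $G_b$ supported in the collar.

\begin{lemma}\label{energy}
If $\e$ is small, depending only on $\bar g$ and $B_0$, then
$\|U\|_t\le C[\sL U]_t$ for all $U\in\Cd$ and $t\le\tau$.
\end{lemma}

\begin{proof}
Let $\cF=\sL U$. With $i,j$ denoting coordinates on $S$ or on $\Si$, set
\begin{align*}
2\widetilde E(t)={}&\int_{S_t}-g^{tt}|k_t|^2+g^{ij}\la D_ik,D_jk\ra\\
&+\int_{\Si_t}-Z^{tt}f_t^2+Z^{ij}f_if_j-\g^{tt}w_t^2+\g^{ij}w_iw_j
-\la\sB_t\xi,\xi\ra .
\end{align*}
By admissibility, the quadratic forms in $Dk$, $df$ and $dw$ are positive definite.
Moreover
\[
\Big|\int_{\Si_t}\la\sB_t\xi,\xi\ra\Big|\le C_0\e\|z\|^2_{H^{1/2}(\Si_t)}
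+C\|z\|_{L^2(\Si_t)}\|f\|_{H^1(\Si_t)},
\]
with $C_0$ independent of $\e$. We fix $\e$ so that, by the trace theorem on the
collar, the first term is absorbed by the bulk energy. For the second we use
$\|z\|_{L^2(\Si_t)}^2\le C\|k\|_{L^2(S_t)}\|k\|_{H^1(S_t)}$. The squared $L^2$ norms
of $k,f,w$ at time $t$ are at most $C\int_0^tE$. Therefore
\begin{equation}\label{coerc}
E(t)\le C\widetilde E(t)+C\int_0^tE .
\end{equation}

Multiply the wave equations in \eqref{model} by $k_t$, $f_t$ and $w_t$, and add.
The bulk equation produces the flux
$\la D_\nu y,y_t\ra+\la D_\nu z,z_t\ra$ on $\Si_t$, into which we substitute the
boundary conditions. The terms containing $B_0,B_1,B_2$ add up to
\[
\int_{\Si_t}\la\sB\xi,\xi_t\ra=\int_{\Si_t}\la\sB_t\xi,\xi_t\ra
=\frac12\frac d{dt}\int_{\Si_t}\la\sB_t\xi,\xi\ra+O(E).
\]
Consequently
\begin{equation}\label{id}
\frac{d\widetilde E}{dt}+\int_{\Si_t}\alpha r_t^2=\int_{S_t}\la F,k_t\ra
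+\int_{\Si_t}\la\p_tG_y,D_\nu y\ra+\la G_b,b_t\ra+G_rr_t+G_ff_t+G_ww_t+O(E).
\end{equation}
We claim that the time integral of each source term is at most
$C[\cF]_t\|U\|_t$. This is immediate except for $G_b$. For that term, absorb the
density into $\widetilde G$ and use a product measure. Then
\[
\int_{\cC_t}\la G_b,b_t\ra=\int_{M_t}\p_x\la\widetilde G,b_t\ra
=\int_{M_t}\big(\la D_x\widetilde G,b_t\ra-\la\widetilde G_t,D_xb\ra\big)
+\int_{S_t}\la\widetilde G,D_xb\ra ,
\]
and $\|\widetilde G\|_{L^2(S_t)}\le C\|\widetilde G\|_{H^1(M_t)}$ proves the claim.

Next multiply the $\mathbb Y$-component of the bulk equation by $\chi D_\nu y$ and
integrate over $M_t$. The flux through $\cC_t$ is
$\frac12(|D_\nu y|^2-\g^{ab}\la D_ay,D_by\ra)$, and $y=G_y$ there. Hence
\begin{equation}\label{rellich}
\int_{\cC_t}|D_\nu y|^2\le C\sup_{s\le t}E(s)+C[\cF]_t^2 .
\end{equation}
Together, \eqref{coerc}--\eqref{rellich} give
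$\|U\|_t^2\le C\int_0^t\|U\|_s^2\,ds+C[\cF]_t\|U\|_t+C[\cF]_t^2$. Gronwall's
inequality completes the proof.
\end{proof}

\begin{proposition}\label{tame}
For $\e$ as above and $\cF\in\Cd$, a system of model type has a unique solution
$U\in\Cd$, and for all $m$
\begin{equation}\label{tameest}
|U|_m\le C_m\big(|\cF|_{m+d}+|g|_{m+d}|\cF|_d\big).
\end{equation}
The same holds for \eqref{sys}, with $J$ in place of $\cF$.
\end{proposition}

\begin{proof}
By Lemma \ref{energy} and Lemma \ref{galerkin} below, $\sL$ is bijective on $\Cd$.
For $\eta\ge1$ put $\|U\|_{(\eta)}=\sup_te^{-\eta t}\|U\|_t$, and define
$[\cF]_{(\eta)}$ in the same way. If $\sK$ is subordinate and $|\sK|_1$ is the $C^1$
norm of its coefficients, then
\begin{equation}\label{small}
[\sK U]_{(\eta)}\le C|\sK|_1\,\eta^{-1/2}\|U\|_{(\eta)} .
\end{equation}
Indeed, every entry of \eqref{sub} other than $D_\nu y$ and $\p_tr$ contributes at
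most $C|\sK|_1(\int_0^tE)^{1/2}$ to $[\sK U]_t$. For $G_b$ one uses the extensions
$\chi k,\chi f,\chi w$. For the two remaining entries, cut $[0,t]$ into intervals of
length at most $1/\eta$ and apply Cauchy--Schwarz:
\[
\int_0^t\|(D_\nu y,\p_tr)\|_{L^2(\Si_s)}ds
\le\eta^{-1/2}\sum_{0\le j\le\eta t}\|U\|_{t-j/\eta}
\le C\eta^{-1/2}e^{\eta t}\|U\|_{(\eta)}.
\]

Let $X_1,\dots,X_q$ generate the smooth vector fields tangent to $\cC$, and let
$D^I$ denote products of the $D_{X_i}$. Put $\Gamma_j=1+|g|_{j+d}$. By interpolation
and \eqref{nbhd}, $\Gamma_i\Gamma_j\le C\Gamma_{i+j}$. We claim that
\begin{equation}\label{comm}
\sL D^IU=\sum_{|I'|\le|I|}\big(\varphi_{II'}D^{I'}\sL U+\sK_{II'}D^{I'}U\big),\qquad
D^I\sK U=\sum_{|I'|\le|I|}\widetilde\sK_{II'}D^{I'}U .
\end{equation}
Here $\varphi_{II'}$ multiplies each row by a function, $\sK_{II'}$ and
$\widetilde\sK_{II'}$ are subordinate, and all three have $C^1$ norm at most
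$C\Gamma_{|I|-|I'|}$.

It suffices to check this for one vector field $X=X_i$ and iterate. The commutator
$[D_X,\Box_g]$ has a scalar principal symbol. Since $\cC$ is noncharacteristic, we
can subtract a multiple of $\Box_g$ so that this symbol vanishes on $dx$ along
$\cC$. What remains is of first order in $k$ and the $D_{X_j}k$. Similarly,
$[D_X,D_\nu]$ is a multiple of $D_\nu$ plus a tangential operator. It preserves the
splitting, and $D_\nu z$ is eliminated by the third line of \eqref{model}. All other
commutators are tangential. They have order at most two on $f,w$ in the last two
rows, and order at most one otherwise. This proves \eqref{comm}.

Now define
\[
\cN_m(U)=\sum_{|I|\le m}\Gamma_{m-|I|}\|D^IU\|_{(\eta)},\qquad
\cN_m'(\cF)=\sum_{|I|\le m}\Gamma_{m-|I|}[D^I\cF]_{(\eta)} .
\]
Lemma \ref{energy}, \eqref{small} and \eqref{comm} give, with $C_m$ independent of
$\eta$,
\[
\cN_m(U)\le C_m\cN_m'(\sL U)+C_m\eta^{-1/2}\cN_m(U),\qquad
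\cN_m'(\sK U)\le C_m\eta^{-1/2}\cN_m(U).
\]
So for a large $\eta=\eta_m$, independent of $g$ and $\tau$, the operator
$\sL^{-1}\sK$ has norm at most $\frac12$ for $\cN_m$. This gives uniqueness. The series
$U=\sum_i(-\sL^{-1}\sK)^i\sL^{-1}\cF=\sum_iU_i$ converges absolutely for every
$\cN_m$, and $\cN_m(U)\le C_m\cN'_m(\cF)$.

It remains to estimate normal derivatives. The bulk equation expresses $D_x^2k$
through $F$ and terms containing at most one $D_x$. Induction on the number of
factors $D_x$ gives, for smooth solutions of the bulk equation with or without its
subordinate terms,
\begin{equation}\label{normal}
\sum_{j\le m}\Gamma_{m-j}\|k\|_{H^{j+1}(M_\tau)}\le
C_m\Big(\cN_m(U)+\sum_{j<m}\Gamma_{m-1-j}\|F\|_{H^j(M_\tau)}\Big).
\end{equation}
For fixed $g$ this shows
$\|k_{i+1}\|_{H^{m+1}}\le C(\cN_m(U_{i+1})+\|k_i\|_{H^m})$. By induction on $m$, the
series converges in every Sobolev space, so $U\in\Cd$. Finally apply
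\eqref{normal} to $U$ itself. Interpolation gives
$\cN'_m(\cF)\le C_m(|\cF|_{m+1}+\Gamma_m|\cF|_1)$, and Sobolev embedding then gives
\eqref{tameest} with a larger $d$. The last statement follows from Lemma
\ref{reduce}.
\end{proof}

\section{Local well-posedness for the IBVP}

Let $Q$ be the projection onto $\s$-trace-free symmetric forms on $\cC$, and put
\[
\cP(g)=\big(\cE(g),\ Q\g,\ \Psi(g)-\psi\big).
\]
Let $g_0$ be a formal solution. We look for a zero $g$ of $\cP$ with $g-g_0\in\Cd$.
Every $g$ with $g-g_0\in\Cd$ induces $\bI$, and $\cP(g)$, extended by zero to $t<0$,
lies in $\Cd$.

\begin{lemma}\label{newton}
Let $g-g_0\in\Cd$, let $g$ satisfy \eqref{nbhd}, and put $P=\cP(g)$. There is
$h\in\Cd$ such that
\[
|h|_m\le C_m\big(|P|_{m+d}+|g|_{m+d}|P|_d\big),\qquad |P+\cP'h|_0\le C|P|_d^2 .
\]
\end{lemma}

\begin{proof}
Solve \eqref{sys} with
\[
J=\big(-\cE,\ -Q\g,\ 0,\ 0,\ 0,\ \ell^{-1}(\psi-\widehat\Psi),\
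\ell^{-1}(\psi-\Psi)\big),
\]
which by \eqref{gauss} is pointwise linear in $P$. Take $X=\chi f\nu$ in
\eqref{hdef}. The first estimate follows from Proposition \ref{tame}. By
\eqref{sys} and \eqref{bianchi},
\begin{equation}\label{err}
P+\cP'h=\big(\delta^*V+\cL_X\cE,\ \ u\,Q\g,\ \ -\ell c_2V(\nu)\big).
\end{equation}
So it suffices to prove $|V|_1\le C|P|_d^2$.

Linearize $\beta\cE=0$ in the direction $k$ and use $\cE'k=\delta^*V-\cE$. This
gives
\begin{equation}\label{Vbulk}
\Box V+\Ric(V)=-2\beta'_k\,\cE .
\end{equation}
Next linearize \eqref{gauss} in the direction $h$. By \eqref{s3}, the left side is
$-\cG(\cE)-c_2V(\nu)$. The right side is
$\cG(\delta^*V-\cE+\cL_X\cE)+\cG'_h\cE$. Hence
\[
\cG(\delta^*V)+c_2V(\nu)=-\cG(\cL_X\cE)-\cG'_h\cE\qquad\text{on }\cC .
\]
By \eqref{s2}, $V^\top=-V(\nu)T$ on $\cC$. Up to terms of order zero,
$\cG(\delta^*V)$ equals $\dv_\g V^\top-\nu(V(\nu))$. Therefore
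\begin{equation}\label{Vbdry}
(\nu+T)\big(V(\nu)\big)+O(V)=\cG(\cL_X\cE)+\cG'_h\cE .
\end{equation}
Equations \eqref{Vbulk}, \eqref{s2} and \eqref{Vbdry} form a system as in Remark
\ref{somm}. Its sources are bilinear in finitely many derivatives of $\cE$ and
$U$. Proposition \ref{tame} gives the required bound, after increasing $d$.
\end{proof}

We use the iteration of Moser \cite{Mo}. It requires smoothing operators
$\mathsf S_\lambda:\Cd\to\Cd$, $\lambda\ge1$, such that, uniformly in $\tau$,
\begin{equation}\label{smooth}
|\mathsf S_\lambda h|_m\le C\lambda^{m-j}|h|_j,\qquad
|h-\mathsf S_\lambda h|_j\le C\lambda^{j-m}|h|_m\qquad(j\le m).
\end{equation}
By the Paley--Wiener theorem, $1-\exp(-\zeta^{-1/2}e^{-\zeta^{1/2}})$ is the Laplace
transform of a Schwartz function supported in $[0,\infty)$, with integral one and
all higher moments zero. We obtain $\mathsf S_\lambda$ from a partition of unity on
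$S$ by convolving in each coordinate with this kernel at scale $1/\lambda$, and
cutting off. Only smaller values of $t$ and $x$ enter, so $\Cd$ is preserved and no
extension is needed. Taylor's formula gives \eqref{smooth}.

\begin{proposition}\label{moser}
Let $g_0$ be a formal solution with $|g_0-\bar g|_{d+2}\le\delta/2$, and put
$q=4(d+3)$. If $\lambda_0$ is large and $|\cP(g_0)|_0\le\lambda_0^{-12q}$ on $M_\tau$,
then $\cP$ has a zero $g$ on $M_\tau$ with $g-g_0\in\Cd$ and
$|g-g_0|_m\le C_m/\lambda_0$. The constants and the threshold for $\lambda_0$ are
independent of $\tau$, and uniform along $C^\infty$-convergent sequences of
$(g_0,\s,\psi,\ell)$.
\end{proposition}

\begin{proof}
Put $\lambda_{j+1}=\lambda_j^{5/4}$ and $g_{j+1}=g_j+\mathsf S_{\lambda_j}h_j$, where
$h_j$ is given by Lemma \ref{newton} at $g_j$. Write $P_j=\cP(g_j)$. We show by
induction that
\[
|g_j-\bar g|_{d+2}\le\delta,\qquad |P_j|_0\le\lambda_j^{-12q}.
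\]
Assume this up to $j$. For $i\le j$ we have $|P_i|_m\le C_m(1+|g_i|_{m+2})$, and so
$|h_i|_m\le C_m(1+|g_i|_{m+d+2})$. By \eqref{smooth},
\[
1+|g_{i+1}|_m\le C_m\lambda_i^{d+2}(1+|g_i|_m)\qquad(m\ge d+2).
\]
Now $\prod_{i<j}\lambda_i\le\lambda_j^4$, and $\prod_{i<j}(C_m/\lambda_i)$ is bounded
independently of $j$ and of $\lambda_0\ge2$. Hence
$1+|g_j|_m\le C_m\lambda_j^{q}$ for every $m$. Interpolation and Lemma \ref{newton}
then give
\[
|P_j|_m\le C_m|P_j|_0^{4/5}|P_j|_{5m}^{1/5}\le C_m\lambda_j^{-9q},\qquad
|h_j|_m\le C_m\lambda_j^{-8q}.
\]
The same bounds hold for $i<j$, so
$|g_{j+1}-g_0|_m\le C_m\sum_i\lambda_i^{-8q}\le C_m/\lambda_0$. This proves the first
inductive claim. By Taylor's formula,
\[
|P_{j+1}|_0\le|P_j+\cP'h_j|_0+C|h_j-\mathsf S_{\lambda_j}h_j|_2+C|h_j|_2^2
\le C\lambda_j^{-16q}.
\]
For large $\lambda_0$ this is at most $\lambda_j^{-15q}=\lambda_{j+1}^{-12q}$, which
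closes the induction. The sequence $g_j$ converges in every $C^m$ to a zero of
$\cP$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
(1) Take $\bar g=g_0$ to be a formal solution, with the product structure chosen as
in \S1.1. Since $|\cP(g_0)|_0\to0$ as $\tau\to0$, Proposition \ref{moser} applies for
small $\tau$.

(2) Take $\bar g=g$ and $\tau_0=\tau$. By Lemma \ref{formal}(2), the $i$-th data have
formal solutions $g_{0,i}\to g$. The corresponding errors $\cP_i(g_{0,i})$ tend to
zero on $M_\tau$. Apply Proposition \ref{moser} with $\lambda_{0,i}\to\infty$.
\end{proof}

\section{Geometric uniqueness and the space of solutions}

\subsection{Uniqueness}

\begin{proof}[Proof of Theorem \ref{unique}]
Put $g=\bar g=g_1$, which we may take to be $\ell$-admissible on $M_{\tau_0}$. By
Lemma \ref{formal}(1), we may assume $g_2-g\in\Cd$.

Extend $g$ across $\p M$, and solve for a wave map $\phi$ from $(M_\tau,g_2)$ into
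this extension, with the Cauchy data and the Dirichlet data of the identity. This
is a semilinear wave system with Dirichlet conditions. The identity solves it to
infinite order on $S$, so all corner conditions hold. Thus there is a smooth
solution for small $\tau$, equal to the identity to infinite order on $S$; it is
obtained by Picard iteration from the linear theory \cite[\S24.1]{Ho}. Replace $g_2$
by $\phi_*g_2$, which does not change the data. Then $h=g_2-g\in\Cd$ satisfies
\[
g_2^{\alpha\beta}\big(\nabla_\alpha h_{\beta\mu}
-\tfrac12\nabla_\mu h_{\alpha\beta}\big)=0 .
\]
Call a section in $\Cd$ \emph{quadratic} if its $C^m$ norm is at most
$C_m|h|_2|h|_{m+2}$ for all $m$, uniformly for small $\tau$. Both metrics satisfy
$\cE=0$ and $\Psi=\widehat\Psi=\psi$. By Taylor's formula, $\beta h$, $\cE'h$,
$\Psi'h$ and $\widehat\Psi'h$ are quadratic. Also $h^\top=u\g$ for some $u\in\Cd$.

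We now split $h$ as in \eqref{hdef}. Write $v(k)$ for the component $v$ of a tensor
$k$, and consider the problem
\begin{equation}\label{X}
\Box X+\Lambda X=0\ \text{ in }M_\tau,\qquad X^\top=0,\quad
v(h-\cL_Xg)=(n-1)u+\ell^{-1}X(\nu)\ \text{ on }\cC_\tau .
\end{equation}
We have $-v=(1-\e^2)p+\e^2a_0$. If $X^\top=0$ on $\cC$, then up to terms of order zero
the tensor $\cL_Xg$ has $p=\nu(X(\nu))$ and $a_0=\nu(X(T))+T(X(\nu))$ there. Thus, with
$\varrho=(1-\e^2)X(\nu)+\e^2X(T)$,
\[
-v(\cL_Xg)=\nu(\varrho)+\frac{\e^2}{1-\e^2}\,T(\varrho)+O(X).
\]
By Remark \ref{somm} and Proposition \ref{tame}, \eqref{X} has a solution $X\in\Cd$.

Put $k=h-\cL_Xg$, $f=X(\nu)|_\cC$ and $w=(n-1)u+\ell^{-1}f$. By \eqref{bianchi},
$\beta k=\beta h$ and $Lk=Lh$. Hence $U=(k,f,w)$ solves \eqref{sys} with $J_1=J_2=0$
and all other $J_i$ quadratic. It follows that
$|U|_m\le C_m|h|_2|h|_{m+d+2}$. The field $X$ also solves a Dirichlet problem with
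boundary value $f\nu$, so $|X|_3\le C|f|_{d+3}$. Altogether
\[
|h|_2\le C|h|_2\,|h|_{2d+5},
\]
with $C$ independent of $\tau$. Since $h\in\Cd$, $|h|_{2d+5}\to0$ as $\tau\to0$. Thus
$h=0$ for small $\tau$.
\end{proof}

\subsection{The space of all solutions}

\begin{proof}[Proof of Theorem \ref{moduli}]
We use the notation of \S6.3, write $\mu=\mu(\bI)$, and let $\|\cdot\|$ be the
maximum norm on $\Si$.

First, every element of $\mathcal I\times_c\mathcal B$ is admissible for
$\ell=\ell(\bI,\psi)$. Indeed $\ell\mu\le\frac1{10}$ and $\ell\|\psi\|\le\frac1{10}$.
Hence $1+2\ell\tr A_\Si\ge\frac45$, and \eqref{cornerR} gives
$\ell\|H\|\le\frac54(\frac1{10}+\frac1{100})<\frac15$. By \eqref{cornerZ},
$Z(N,N)<0$ and $\ell Z|_{T\Si}\ge(1-\frac25-\frac15)\,\g|_{T\Si}$.

Next let $g$ be any solution. The equation for $\ell_g$ is
\[
\varphi(\ell):=\ell\,\big(\mu+\|H+\ell R_\g\|\big)=\tfrac1{10}.
\]
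All its roots lie in $(0,\ell_*]$, where $\ell_*=1/(10\mu)$. There is at least one,
since $\varphi(0)=0$ and $\varphi(\ell_*)\ge\frac1{10}$. By \eqref{cornerR},
$\|R_\g\|\le2\mu\|H\|+\mu^2$. So for $0\le\ell_1<\ell_2\le\ell_*$,
\[
\frac{\varphi(\ell_2)-\varphi(\ell_1)}{\ell_2-\ell_1}\ge
\mu+\|H\|-(\ell_1+\ell_2)\|R_\g\|\ge\mu+\|H\|-\tfrac15(2\|H\|+\mu)>0 .
\]
Thus $\ell_g$ is unique and $D$ is well defined.

The value $D(g)$ determines $\ell_g$ by \eqref{ell}, so Theorem \ref{unique} shows
that $D$ is injective. Given data in $\mathcal I\times_c\mathcal B$, Theorem
\ref{exist}(1) gives a solution $g$ for $\ell=\ell(\bI,\psi)$. Then $\ell_g=\ell$ by
the uniqueness of $\ell_g$, so $D$ is surjective. Equivariance holds because
\eqref{ell} is invariant under diffeomorphisms. Since \eqref{ell} is continuous in
the data, the last statement follows from Theorem \ref{exist}(2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
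Put $c=1/(2(n-1)\ell)$. Let $S$ be a flat annulus $\{\rho_1\le\rho\le\rho_2\}$ in a
spacelike hyperplane of $\bR^{1,n}$, with $\rho_1>1/c$. The outer boundary of the
spacetime is the static cylinder. The inner boundary is a round tube of increasing
radius $\rho(t)$, parametrized so that $\g=\rho^2(-dt^2+g_{S^{n-1}})$. Its conformal
class does not depend on the function $\rho$. The eigenvalues of $-A$ are
$\varkappa=\rho^{-2}(\rho^2+\rho'^2)^{1/2}$, with multiplicity $n-1$, and
$d(\rho\varkappa)/d\rho$. Write $\varkappa=c+\omega$. In $H+\ell(H^2-|A|^2)$ the terms
linear in $\omega$ cancel, and
\[
H+\ell R_\g=-\frac{nc}2+\ell(n-1)\,\rho^{1-n}\frac d{d\rho}\big(\rho^n\omega^2\big).
\]
Let $\vartheta(t)=e^{-2/t}$ and prescribe
$\psi=-\frac{nc}2+\ell(n-1)\vartheta'$. With $Y=\rho^n\omega^2$ and either sign, it
suffices to solve
\[
\rho'=\rho\big(\rho^2(c\pm\rho^{-n/2}|Y|^{1/2})^2-1\big)^{1/2},\qquad
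Y'=\vartheta'\rho^{n-1}\rho',\qquad \rho(0)=\rho_1,\quad Y(0)=0 .
\]
Peano's theorem gives a $C^1$ solution for each sign. Since $\rho'(0)>0$, $Y$ is
comparable to $\vartheta$ near $t=0$, so the solution is smooth for $t>0$. The
function $s=Y^{1/2}$ satisfies $s'=\vartheta'G(\rho,s)/s$ with $G$ smooth. By
induction, $s^{(j)}=O(t^{-2j}e^{-1/t})$ and all derivatives of $\rho$ are bounded.
Hence both tubes are smooth up to $t=0$. There they have the same angle, and
$A=-c\g$, so $Z=0$. The two flat spacetimes have the same data. However, for $t>0$
one has $\varkappa>c$ and the other has $\varkappa<c$.
\end{proof}

\section{Appendix}

\subsection{Solvability of the model problem}

\begin{lemma}\label{galerkin}
For $\e$ as in Lemma \ref{energy} and $\cF\in\Cd$, the system \eqref{model} has a
solution in $\Cd$.
\end{lemma}

\begin{proof}
The equation for $w$ is a separate wave equation on $[0,\tau]\times\Si$. Subtracting
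a section with $y=G_y$, $z=0$ and $D_\nu z=(G_b,G_r)$ on $\cC$, we may assume that
$G_y,G_b,G_r$ vanish. Let $W=(k,f)$ and
\[
\cH=L^2(S)\times L^2(\Si),\qquad
\cV=\{(k,f)\in H^1(S)\times H^1(\Si):\ y|_\Si=0\}.
\]
Pair the equations with $\Phi\in\cV$ and integrate by parts in space. This gives
\begin{equation}\label{weak}
\mathfrak m(\ddot W,\Phi)+\mathfrak c(\dot W,\Phi)+\mathfrak a(W,\Phi)
=\big(\cF_0+\mathfrak l(W,\dot W),\Phi\big)_\cH ,
\end{equation}
where $\cF_0\in\Cd$, everything depends smoothly on $t$, and
$\mathfrak l:\cV\times\cH\to\cH$ is bounded. The forms $\mathfrak m$ and $\mathfrak a$
are symmetric, and $\mathfrak m(\dot W,\dot W)+\mathfrak a(W,W)$ is $2\widetilde E$
without the terms in $w$. So $\mathfrak m$ is an equivalent inner product on $\cH$,
and $\mathfrak a$ satisfies G{\aa}rding's inequality on $\cV$, by the proof of
\eqref{coerc}. The form $\mathfrak c$ is the sum of the nonnegative form
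$\int_\Si\alpha r\tilde r$ and of skew forms coming from $g^{ti}$, $Z^{ti}$ and
$\sB^0$. Writing boundary integrals of products of components of $k$ as
$\int_S\p_x(\chi\,\cdot)$, we have $\mathfrak c=\mathfrak c_1+\mathfrak c_2$, with
$\mathfrak c_1$ bounded on $\cV\times\cH$ and $\mathfrak c_2$ bounded on
$\cH\times\cV$.

Solve \eqref{weak} with zero initial data on increasing finite dimensional subspaces
with dense union in $\cV$. For such a solution put $Y_{-1}=0$ and
\[
Y_j=\sum_{i\le j}\|\p_t^{i+1}W\|_\cH^2+\|\p_t^iW\|_\cV^2 .
\]
Differentiate \eqref{weak} $j$ times, take $\Phi=\p_t^{j+1}W$, and integrate in $t$.
The term $\mathfrak c(\Phi,\Phi)$ is nonnegative. Wherever a derivative falls on
$\mathfrak a$ or $\mathfrak c_2$, move one derivative off $\Phi$ by integrating by
parts in $t$. We obtain
\[
Y_j(t)\le C_j\Big(1+\int_0^tY_j+Y_{j-1}(t)^{1/2}Y_j(t)^{1/2}\Big),
\]
uniformly in the subspace. By induction and Gronwall's inequality each $Y_j$ is
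bounded. A weak limit is a solution $W\in C^\infty([0,\tau];\cV)$ of \eqref{weak}
which vanishes to infinite order at $t=0$.

At fixed $t$, \eqref{weak} is an elliptic equation for $f$ on $\Si$ and a coercive
variational boundary problem for $k$. For the latter, interior data in $H^{s-1}(S)$
and natural boundary data in $H^{s-1/2}(\Si)$ give $k\in H^{s+1}(S)$, by the method of
tangential difference quotients \cite{Ni}. Suppose that $W$ is smooth in $t$ with
values in $H^s\times H^s$, $s\ge1$. The source of the equation for $f$ lies in
$H^{s-3/2}$, so $f\in H^{s+1/2}$. Then $k\in H^{s+1}$, and returning to the equation
for $f$ gives $f\in H^{s+1}$. All of this holds smoothly in $t$. Hence $W\in\Cd$.
\end{proof}

\subsection{Linearization formulas}
Modulo undifferentiated terms in $k$, a first order operator can be computed with
constant coefficients. Since $\tr_gk=2p+2\tr k^\top$, the definition of $\beta$ gives
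\begin{equation}\label{linV}
(\beta k)^\top\equiv\nabla_\nu a-dp+\dv_\g k^\top-d\tr k^\top,\qquad
(\beta k)(\nu)\equiv\nu(p)+\dv_\g a .
\end{equation}
The variation of the Christoffel symbols gives
$A'k\equiv\frac12\nabla_\nu k^\top-\delta_\g^*a$. If $X=f\nu$ on $\cC$, then $\cL_Xg$
changes $(\g,A)$ as the normal motion of $\cC$ with speed $f$ does. Thus
$\g'=2fA$ and $A'\equiv-\nabla^2f$, the Hessian being that of $\g$. Since
$(H^2-|A|^2)'\equiv2\la\Pi,A'\ra$, for $h$ as in \eqref{hdef} we obtain
\begin{equation}\label{linPsi}
\ell^{-1}\widehat\Psi'h\equiv
\big\la Z,\ \tfrac12\nabla_\nu k^\top-\nabla a-\nabla^2f\big\ra .
\end{equation}
If $h^\top=u\g$, then $R_\g'=-(n-1)\Box_\g u-uR_\g$, and so
\begin{equation}\label{linPsi2}
\ell^{-1}\Psi'h\equiv-(n-1)\Box_\g u+\ell^{-1}
\big(\tfrac12\tr\nabla_\nu k^\top-\dv_\g a-\Box_\g f\big).
\end{equation}

\subsection{Geometry at the corner}
On $\Si$ we have $\nu=\sinh\theta\,\nu_S+\cosh\theta\,\mathsf n$. Let $\mathrm{II}$ be
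the second fundamental form of $\Si$ in $(S,g_S)$. The components
\[
A_\Si:=A|_{T\Si}=\sinh\theta\,\kappa|_{T\Si}+\cosh\theta\,\mathrm{II},\qquad
A_N:=A(N,\cdot)|_{T\Si}=-d\theta-\kappa(\mathsf n,\cdot)|_{T\Si}
\]
depend only on $\bI$. The same is then true of
\begin{equation}\label{mu}
\begin{gathered}
R_0=2|A_N|^2-|A_\Si|^2-(\tr A_\Si)^2+(n-1)\Lambda,\\
\mu(\bI)=1+\max_\Si\big(|A_\Si|+|\tr A_\Si|+|R_0|^{1/2}\big).
\end{gathered}
\end{equation}
Since $A(N,N)=\tr A_\Si-H$, the Gauss equation shows that a formal solution
satisfies
\begin{equation}\label{cornerR}
R_\g=2H\tr A_\Si+R_0,\qquad \psi=(1+2\ell\tr A_\Si)H+\ell R_0\qquad\text{on }\Si .
\end{equation}
Moreover
\begin{equation}\label{cornerZ}
\ell Z(N,N)=-(1+2\ell\tr A_\Si),\qquad
\ell Z|_{T\Si}=(1+2\ell H)\,\g|_{T\Si}-2\ell A_\Si .
\end{equation}
When $Z(N,N)\ne0$, \eqref{cornerR} determines $H$ on $\Si$. Thus \eqref{adm} depends
only on $\bI$, $\psi|_\Si$ and $\ell$.

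\begin{lemma}\label{formal}
Consider $\ell$-compatible data with $1+2\ell\tr A_\Si>0$.
\begin{enumerate}
\item If $g_1,g_2$ are formal solutions, then $\phi^*g_2-g_1\in\Cd$ for a
diffeomorphism $\phi$ near $S$ which is the identity on $S\cup\cC$.
\item Let $g$ be a formal solution on $M_\tau$. If $\ell_i\to\ell$ and a sequence of
$\ell_i$-compatible data converges smoothly to the given data, then for large $i$
they have formal solutions $g_{0,i}\to g$ in $C^\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work with Taylor series along $S$. Extend a formal solution $g$ across $\p M$ and
use Gaussian coordinates off $S$. This gives $g=\Phi^*\hat g$, where
$\hat g=-ds^2+g_s$ and $\Phi|_S$ is the identity. The Einstein evolution equations
determine the Taylor series of $\hat g$ along $S$ from $(g_S,\kappa)$. We claim that the
data also determine the Taylor series of $\iota=\Phi|_\cC$ along $\Si$.

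Write $\iota^*\hat g=\Omega\,\s$, and use coordinates $(t,x^i)$ on $\cC$. At $t=0$ the
map $\iota$ is the inclusion, and the volume element of $\Si$ determines $\Omega$. Then
$\p_t\iota$ is determined by $\theta$ and by the lapse and shift of $\Omega\s$. Suppose
that the $t$-derivatives of $\iota$ are known up to order $j\ge1$. The volume element of
$\Si_t$ gives those of $\Omega$ up to order $j$. Applying $\p_t^j$ to the $ti$ and $tt$
components of $\iota^*\hat g=\Omega\s$ gives the part of $\p_t^{j+1}\iota$ tangent to
$\cC$. Finally, $A_{ab}=-\hat g(\nu,\hat\nabla_a\p_b\iota)$, and $\widehat\Psi$ is affine
in $A_{tt}$ with coefficient $\ell Z^{tt}$, which is nonzero by \eqref{cornerZ}.
Applying $\p_t^{j-1}$ to $\widehat\Psi=\psi$ therefore gives the normal part of
$\p_t^{j+1}\iota$. This proves the claim. Every coefficient obtained in this way depends
continuously on the data and on $\ell$.

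(1) By the claim, the series $\Phi_2^{-1}\circ\Phi_1$ restricts to the identity on $\cC$.
Using Borel's lemma and an auxiliary Riemannian metric, realize it as $\exp Y$ for a
vector field $Y$. Then $Y=0$ on $S$ and $Y|_\cC\in\Cd$. The map
$\phi=\exp(Y-\chi\,Y|_\cC)$ has the same Taylor series and is the identity on $S\cup\cC$.

(2) The series $\hat g_i,\iota_i$ of the $i$-th data converge to $\hat g,\iota$
coefficientwise. By means of an auxiliary exponential map, regard the Taylor
coefficients of $\Phi$ as sections of $\bR\oplus TS$. Add to them the coefficients of
$\iota_i-\iota$, extended over the collar with the cutoff $\chi$. This gives series
$\Phi_i\to\Phi$ with $\Phi_i|_\cC=\iota_i$. Since the $i$-th data are compatible,
$\Phi_i^*\hat g_i$ is the Taylor series of a formal solution for them, and it converges
to the series of $g$. By Borel's lemma, the map taking a smooth tensor on
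$[-1,\tau]\times S$ to its Taylor series is a continuous linear surjection of Fr\'echet
spaces. It is therefore open, and the sequence lifts to $g_{0,i}\to g$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AA} Z. An and M. T. Anderson, \emph{On the initial boundary value problem for
the vacuum Einstein equations and geometric uniqueness}, arXiv:2005.01623.

\bibitem{AA1} Z. An and M. T. Anderson, \emph{Well-posed geometric boundary data in
General Relativity, I: Dirichlet boundary data}, arXiv:2505.07128.

\bibitem{AA2} Z. An and M. T. Anderson, \emph{Well-posed geometric boundary data in
General Relativity, II: twisted Dirichlet boundary data}, arXiv:2507.15567.

\bibitem{AA3} Z. An and M. T. Anderson, \emph{Well-posed geometric boundary data in
General Relativity, III: Conformal-mean curvature boundary data}, arXiv:2503.12599.

\bibitem{An} M. T. Anderson, \emph{On boundary value problems for Einstein metrics},
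Geom. Topol. \textbf{12} (2008).

\bibitem{DGP} G. Dvali, G. Gabadadze and M. Porrati, \emph{4D gravity on a brane in 5D
Minkowski space}, Phys. Lett. B \textbf{485} (2000).

\bibitem{CB} Y. Four\`es-Bruhat, \emph{Th\'eor\`eme d'existence pour certains syst\`emes
d'\'equations aux d\'eriv\'ees partielles non lin\'eaires}, Acta Math. \textbf{88} (1952).

\bibitem{FS1} G. Fournodavlos and J. Smulevici, \emph{The initial boundary value problem
for the Einstein equations with totally geodesic timelike boundary}, arXiv:2006.01498.

\bibitem{FS2} G. Fournodavlos and J. Smulevici, \emph{The initial boundary value problem
in General Relativity: the umbilic case}, arXiv:2104.08851.

\bibitem{Fr} H. Friedrich, \emph{Initial boundary value problems for Einstein's field
equations and geometric uniqueness}, arXiv:0903.5160.

\bibitem{FN} H. Friedrich and G. Nagy, \emph{The initial boundary value problem for
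Einstein's vacuum field equation}, Comm. Math. Phys. \textbf{201} (1999).

\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators
III}, Springer, 1985.

\bibitem{KRSW} H.-O. Kreiss, O. Reula, O. Sarbach and J. Winicour, \emph{Boundary
conditions for coupled quasilinear wave equations with application to isolated systems},
Comm. Math. Phys. \textbf{289} (2009).

\bibitem{LRSW} X. Liu, H. S. Reall, J. E. Santos and T. Wiseman, \emph{Ill-posedness of
the Cauchy problem for linearized gravity in a cavity with conformal boundary
conditions}, arXiv:2505.20410.

\bibitem{LSW} X. Liu, J. E. Santos and T. Wiseman, \emph{New well-posed boundary
conditions for semi-classical Euclidean gravity}, arXiv:2402.04308.

\bibitem{LPR} M. A. Luty, M. Porrati and R. Rattazzi, \emph{Strong interactions and
stability in the DGP model}, J. High Energy Phys. \textbf{09} (2003), 029.

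\bibitem{Mo} J. Moser, \emph{A new technique for the construction of solutions of
nonlinear differential equations}, Proc. Nat. Acad. Sci. USA \textbf{47} (1961).

\bibitem{Ni} L. Nirenberg, \emph{Remarks on strongly elliptic partial differential
equations}, Comm. Pure Appl. Math. \textbf{8} (1955).

\bibitem{SAL} A. Seifert, F. Abalos and L. Lehner, \emph{Local boundaries in GR and the
gauge question for well-posedness}, arXiv:2612.28212.

\end{thebibliography}

\end{document}
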